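\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem{theol}{Theorem}
\newcommand{\repname}{}
\newtheorem*{repinner}{\repname}
\newenvironment{reptheorem}[1]{\renewcommand{\repname}{Theorem \ref{#1}}\begin{repinner}}{\end{repinner}}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\cic}[1]{\langle #1 \rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\PSL}{PSL}

\title{Generators of the profinite completion of the fundamental group of hyperbolic $3$-manifolds}
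\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct closed hyperbolic $3$-manifolds whose fundamental group needs more generators than its profinite completion, by an arbitrarily large factor. This answers a question of Agol.
\end{abstract}

{\small\textbf{MSC Classification:} 20E18, 20F05, 57K32.}

{\small\textbf{Keywords:} hyperbolic manifolds, rank, profinite completions, Dehn fillings.}

\section{Introduction}

The finite quotients of the fundamental group of a $3$-manifold $M$ carry a large part of its geometry. The profinite completion $\widehat{\pi_1(M)}$ detects hyperbolicity (\cite{WZ17}), and it determines a hyperbolic $3$-manifold of finite volume up to finitely many possibilities (\cite{Liu23}; see \cite{Xu26} for recent work on profinite rigidity among these manifolds). In this paper we compare $\pi_1(M)$ and $\widehat{\pi_1(M)}$ through their ranks. For a finitely generated group $G$, let $d(G)$ be the minimal number of generators of $G$ and $d(\widehat G)$ the minimal number of topological generators of $\widehat G$. The second number is the largest rank of a finite quotient of $G$ (see \cite[Section 2.5]{RZ10}), so $d(\widehat G)\leq d(G)$.

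The difference is at most $1$ for polycyclic groups (\cite{LW81}). In general it is unbounded: there are residually finite groups of arbitrarily large rank all of whose finite quotients are $3$-generated (see \cite{Nos83} and the survey \cite{Nik11}). Hyperbolic $3$-manifold groups, however, are approximated very well by their finite quotients. For instance, by the work of Agol and Wise no finitely generated proper subgroup is dense in the profinite completion (see \cite{AFW15}). Among the problems closing his ICM address \cite{Ago14}, Agol asked whether $d(\pi_1(M))=d(\widehat{\pi_1(M)})$ for every hyperbolic $3$-manifold $M$ of finite volume.

We first state the answer for closed manifolds.

\begin{theol}\label{closed}
For every integer $k\geq 3$ there are infinitely many closed orientable hyperbolic $3$-manifolds $M$ such that
$$d(\widehat{\pi_1(M)})\leq 4k^5\qquad\text{and}\qquad d(\pi_1(M))>k^6/5.$$
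\end{theol}

Any $k\geq 20$ answers Agol's question in the negative. We know of no earlier hyperbolic $3$-manifold for which the two ranks were shown to differ. Letting $k$ grow we obtain more.

\begin{corollary}
Let $\alpha<6/5$. There is no constant $c$ such that $d(\pi_1(M))\leq c\, d(\widehat{\pi_1(M)})^{\alpha}$ for all closed hyperbolic $3$-manifolds $M$. In particular, neither the rank nor the Heegaard genus is bounded by a linear function of $d(\widehat{\pi_1(M)})$.
\end{corollary}

We do not decide whether the rank is bounded by some other function of $d(\widehat{\pi_1(M)})$. The construction also gives manifolds with a cusp.

\begin{theol}\label{cusped}
For every integer $k\geq 3$ there are infinitely many orientable hyperbolic $3$-manifolds $M$ of finite volume with one cusp such that $d(\widehat{\pi_1(M)})\leq 4k^5$ and $d(\pi_1(M))>k^6/5$.
\end{theol}

Our strategy has a parallel in the work of Lopes and Zalesskii \cite{LZ24}. They consider a finitely generated prosoluble subgroup $H$ of the fundamental group of an acylindrical graph of profinite groups, and they bound the number of its maximal vertex stabilizers, up to conjugation, by $d(H)$. Their count rests on two facts. Distant stabilizers generate a free product, and, outside degenerate cases, prosolubility allows only one prime to occur in the stabilizers. In our setting the first fact has an analogue and the second does not. The role of the stabilizers is played by the cyclic groups of $n$ short geodesics of $M$. In $\pi_1(M)$ the free products force the rank to be at least proportional to $n$. In the finite quotients we play many coprime exponents against each other at each geodesic, and the count collapses. No theorem of \cite{LZ24} is needed in the proofs.

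The profinite half of the argument is a statement about arbitrary groups. Say that $G$ has an \emph{$(m,g)$-root series} for $x_1,\dots,x_n$ if $G$ is obtained from a $g$-generated subgroup by adjoining conjugates of $x_1,\dots,x_n$ one at a time, in some order, each being an $m$-th root of an element already present.

\begin{theol}\label{roots}
Let $G$ be a group, $x_1,\dots,x_n\in G$ and $g\geq 1$. Let $m_1,\dots,m_k$ be pairwise coprime positive integers. If $G$ has an $(m_j,g)$-root series for $x_1,\dots,x_n$ for every $j$, then $d(\widehat G)\leq g+\lceil n/k\rceil+1$.
\end{theol}

That distinct primes can save generators in finite quotients was observed for free products by Kov\'acs and Sim \cite{KS91} and by Lucchini \cite{Luc01}. The proof of Theorem \ref{roots} depends on the classification of finite simple groups through \cite{LM97} and \cite{DL13}.

The abstract half is an accessibility theorem for Dehn fillings. A sequence of fillings is \emph{generic} if, on every boundary torus, the intersection number of the filling slope with each fixed slope tends to infinity.

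\begin{theol}\label{fillings}
Let $X$ be a compact orientable $3$-manifold with non-empty boundary whose interior is hyperbolic of finite volume, and let $(M_t)$ be a generic sequence of closed Dehn fillings of $X$. Then $d(\pi_1(M_t))>b_1(X)/5$ for all large $t$.
\end{theol}

The behaviour of the Heegaard genus under such fillings was studied by Moriah and Rubinstein \cite{MR97}. For the rank we combine the Nielsen method of Kapovich and Weidmann \cite{KW04} with tameness and a passage to a limit, following the pattern of \cite{KW05} and of Souto \cite{Sou08}.

Section \ref{sec2} collects the facts on Kleinian groups that we use. Theorem \ref{roots} is proved in Section \ref{sec3}. In Section \ref{sec4} we study a class of subgroups of $\pi_1(X)$ whose geometry survives generic filling, and in Section \ref{sec5} we deduce Theorem \ref{fillings}. In Section \ref{sec6} we find finite covers of the complement of the Borromean rings to whose fillings both results apply, which proves Theorems \ref{closed} and \ref{cusped}.

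All $3$-manifolds in the paper are connected and orientable. The trivial group counts as cyclic. When objects depend on $t$, the word \emph{bounded} means bounded independently of $t$. Each theorem above is repeated at the place where it is proved.

\section{Kleinian groups and Dehn fillings}\label{sec2}

In this section and in Sections \ref{sec4} and \ref{sec5}, $X$ is a compact $3$-manifold with non-empty boundary whose interior is a hyperbolic manifold $\HH^3/\Pi$ of finite volume. We write $\calP$ for the set of maximal parabolic subgroups of $\Pi$. Each $P\in\calP$ is isomorphic to $\Z^2$ and is the centralizer in $\Pi$ of each of its non-trivial elements. We fix a point $o\in\HH^3$.

\subsection{Dehn fillings}

\begin{df}[Generic fillings]
For $t=1,2,\dots$ let $M_t$ be obtained by filling every boundary torus $T$ of $X$ along a slope $r_t(T)$. The sequence $(M_t)$ is \emph{generic} if $|\det(s,r_t(T))|\to\infty$ for every $T$ and every non-zero $s\in H_1(T)\cong\Z^2$.
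\end{df}

We fix a generic sequence. Its subsequences are generic as well. The filling slopes leave every finite set, so Thurston's Dehn surgery theorem applies and $M_t$ converges geometrically to $\HH^3/\Pi$. We use this in the following form.

\begin{theo}[{\cite[Chapter 5]{Thu79}, \cite[Chapter E]{BP92}}]\label{thurston}
For large $t$ one can write $M_t=\HH^3/\Gamma_t$ in such a way that the natural epimorphisms $\rho_t:\Pi\to\Gamma_t$ have the following properties, where $\varepsilon>0$ is any sufficiently small constant.
\begin{enumerate}[(i)]
\item $\rho_t(g)\to g$ in $\PSL_2(\mathbb C)$ for every $g\in\Pi$. The kernel of $\rho_t$ on $P\in\calP$ is generated by the filling slope.
\item If $\gamma_t\in\Gamma_t$ and $\dist(o,\gamma_to)$ is bounded, then along a subsequence $\gamma_t=\rho_t(g)$ for a fixed $g\in\Pi$.
\item The points moved at most $\varepsilon$ by some non-trivial element of $\Pi$ form disjoint horoballs $B(P)$, $P\in\calP$. The components of the corresponding set for $\Gamma_t$ are the \emph{tubes} $B_t(P)$, $P\in\calP$, where $B_t(P)$ is a metric neighbourhood of the axis of the cyclic group $\rho_t(P)$. The radii of the tubes tend to infinity, and $B_t(P)\to B(P)$ on compact sets.
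\item Every point of $\HH^3$ is at bounded distance from a tube, and the tori $\partial B_t(P)/\rho_t(P)$ have bounded diameter.
\end{enumerate}
\end{theo}

We choose $\varepsilon$ so small that $o$ lies in no horoball $B(P)$ and distinct horoballs are at distance at least $1$.

\begin{lemma}\label{two tubes}
Let $P,P'\in\calP$ and $\gamma_t\in\Gamma_t$. If $\dist(B_t(P),\gamma_tB_t(P'))$ is bounded, then along a subsequence $\gamma_t\in\rho_t(PgP')$ for a fixed $g\in\Pi$.
\end{lemma}

\begin{proof}
The two tubes are equal or disjoint, so their boundaries are at bounded distance. By Theorem \ref{thurston} (iii) and (iv) these boundaries lie in bounded neighbourhoods of $\rho_t(P)o$ and $\gamma_t\rho_t(P')o$ respectively. Hence some element of $\rho_t(P)\gamma_t\rho_t(P')$ moves $o$ a bounded distance, and Theorem \ref{thurston} (ii) applies.
\end{proof}

The next lemma is the only place where we need the fillings to be generic and not just long.

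\begin{lemma}\label{wide}
Let $P\in\calP$ and let $C$ be either $P$ or a cyclic subgroup of $P$. If $c_t\in C$ and $\dist(o,\rho_t(c_t)o)$ is bounded, then along a subsequence $\rho_t(c_t)=\rho_t(c)$ for a fixed $c\in C$.
\end{lemma}

\begin{proof}
Along a subsequence $\rho_t(c_t)=\rho_t(c)$ with $c\in\Pi$. Since $\rho_t(c)$ centralizes $\rho_t(P)$, in the limit $c$ centralizes $P$, so $c\in P$. It remains to treat $C=\cic{s}$ with $s$ non-trivial. In additive notation $c=c_t+u_tr_t$, where $r_t$ is the filling slope and $u_t\in\Z$. Then $\det(s,c)=u_t\det(s,r_t)$. By genericity $u_t=0$ for large $t$, so $c\in C$.
\end{proof}

\subsection{Geometrically finite subgroups}\label{subsGF}

\begin{df}
For $H\leq\Pi$ let $\beta(H)$ be the dimension of the subspace of $H_1(X;\Q)$ spanned by the image of $H$.
\end{df}

\begin{lemma}\label{tame}
A finitely generated subgroup $H\leq\Pi$ with $\beta(H)\leq b_1(X)-2$ is geometrically finite.
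\end{lemma}

\begin{proof}
By the tameness theorem (\cite{Ago04}, \cite{CG06}) and the covering theorem (\cite{Can96}), a finitely generated geometrically infinite subgroup $H$ is a virtual fibre subgroup. It therefore contains the kernel of an epimorphism from a finite index subgroup of $\Pi$ onto $\Z$, and so $\beta(H)\geq b_1(X)-1$.
\end{proof}

Let $H\leq\Pi$ be geometrically finite. We recall the standard description of its convex hull (see \cite{Bow93}). The groups $P\in\calP$ with $H\cap P\neq1$ fall into finitely many $H$-conjugacy classes. Let $P_1,\dots,P_u$ represent them and put $C_i=H\cap P_i$. Let $\calC$ be the closed convex hull of $Ho$, and let $\calC^0$ be obtained from $\calC$ by removing the interiors of the horoballs $hB(P_i)$, $h\in H$. Then $H$ acts cocompactly on $\calC^0$, and $C_i$ acts cocompactly on $\calC\cap\partial B(P_i)$. So there is a constant $R$ such that $\calC^0$ lies in the $R$-neighbourhood of $Ho$ and each $\calC\cap\partial B(P_i)$ lies in the $R$-neighbourhood of $C_io$.

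\subsection{Auxiliary results}

Fix $\delta>0$ such that $\HH^3$ is $\delta$-hyperbolic. For a non-trivial subgroup $U\leq\Gamma_t$, let $E(U)$ be the set of points moved at most $100\delta$ by some non-trivial element of $U$. Let $\Hull(U)\subseteq\HH^3$ be the closed convex hull of the union of $E(U)$ and the limit set of $U$. It contains the set called $X(U)$ in \cite{KW04}, so the following is a special case of the main technical result of that paper.

\begin{theo}[{\cite[Theorem 2.4]{KW04}}]\label{nielsen}
Suppose that $\Gamma_t$ is generated by non-trivial subgroups $U_1,\dots,U_a$ and elements $\gamma_1,\dots,\gamma_e$. Then either $\Gamma_t=U_1*\cdots*U_a*F$ with $F$ free of rank $e$, or one can replace each $U_i$ by a conjugate and $\gamma_1,\dots,\gamma_e$ by other elements so that they still generate $\Gamma_t$ and one of the following holds:
\begin{enumerate}[(i)]
\item $\dist(\Hull(U_i),\Hull(U_j))\leq D$ for some $i\neq j$;
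\item $\dist(\Hull(U_i),\gamma_j\Hull(U_i))\leq D$ for some $i,j$;
\item some $\gamma_j$ moves a point of $\HH^3$ at most $D$.
\end{enumerate}
The constant $D$ depends only on $a+e$.
\end{theo}

\begin{df}[Scott complexity]
Let $G=J_1*\cdots*J_a*F$ be finitely generated, with each $J_i$ freely indecomposable and non-cyclic and $F$ free of rank $e$. The \emph{complexity} of $G$ is the pair $(a+e,e)$. Pairs are ordered lexicographically.
\end{df}

\begin{theo}[{\cite{Sco73}, see also \cite{Sta77}}]\label{scott}
\begin{enumerate}[(i)]
\item Finitely generated $3$-manifold groups are finitely presented.
\item Let $G$ be as in the definition and let $G\to G'$ be an epimorphism which is injective on each $J_i$. Then either it is an isomorphism or $G'$ has smaller complexity than $G$.
\end{enumerate}
\end{theo}

\section{Coprime roots and profinite completions}\label{sec3}

In this section we bound the number of lifts of a homomorphism to a finite group and then convert this into a bound on the number of generators.

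\begin{df}[Root series]
Let $x_1,\dots,x_n$ be elements of a group $G$. An \emph{$(m,g)$-root series} for $x_1,\dots,x_n$ is a chain $G_0\leq G_1\leq\dots\leq G_n=G$ with
$$d(G_0)\leq g,\qquad G_i=\cic{G_{i-1},y_i},\qquad y_i^m\in G_{i-1},$$
where $y_1,\dots,y_n$ are conjugates of $x_1,\dots,x_n$ taken in some order.
\end{df}

\begin{prop}\label{lifts}
Assume the hypotheses of Theorem \ref{roots}. Let $N$ be a normal subgroup of a finite group $Q$. Then every homomorphism $\bar f:G\to Q/N$ lifts to at most $|N|^{g+n/k}$ homomorphisms $G\to Q$.
\end{prop}

\begin{proof}
The set $\Omega$ of lifts is finite, as $G$ is finitely generated, and we may assume that it is not empty. Choose $f\in\Omega$ uniformly at random. For $A\leq G$ let $h(A)\geq0$ be the Shannon entropy of the random variable $f|_A$. Then $h(G)=\log|\Omega|$. Each $f(x)$ lies in a prescribed coset of $N$, so for finitely generated $A$ we have
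\begin{equation}\label{e1}
h(A)\leq d(A)\log|N|.
\end{equation}
If $C\leq A\cap B$, then
\begin{equation}\label{e2}
h(\cic{A,B})-h(A)\leq h(B)-h(C).
\end{equation}
Indeed, the two sides are the conditional entropies of $f|_B$ given $f|_A$ and given $f|_C$, and $f|_C$ is a function of $f|_A$.

We claim that $h(wAw^{-1})=h(A)$ for all $w\in G$. Let $\nu\in N$ be uniform and independent of $f$. Then $\nu f\nu^{-1}$ is uniform in $\Omega$. Fix $q\in Q$ above $\bar f(w)$ and put $\nu'=q^{-1}\nu f(w)$, which is again uniform in $N$ and independent of $f$. For $a\in A$ we have
$$\nu f(waw^{-1})\nu^{-1}=q\,\bigl(\nu'f(a)\nu'^{-1}\bigr)\,q^{-1}.$$
So the random maps $a\mapsto f(waw^{-1})$ and $a\mapsto qf(a)q^{-1}$ have the same distribution, which proves the claim.

Take the $(m_j,g)$-root series and apply \eqref{e2} to $A=G_{i-1}$, $B=\cic{y_i}$ and $C=\cic{y_i^{m_j}}$. Summing over $i$ and using \eqref{e1} and the claim, we get
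\begin{equation}\label{e3}
h(G)\leq g\log|N|+\sum_{i=1}^n\bigl(h(\cic{x_i})-h(\cic{x_i^{m_j}})\bigr).
\end{equation}
Put $\ell_0=1$ and $\ell_j=m_1\cdots m_j$. Since $m_j$ and $\ell_{j-1}$ are coprime, $x^{m_j}$ and $x^{\ell_{j-1}}$ generate $\cic{x}$ for every $x\in G$. Hence \eqref{e2} gives
$$h(\cic{x})-h(\cic{x^{m_j}})\leq h(\cic{x^{\ell_{j-1}}})-h(\cic{x^{\ell_j}}).$$
The sum of the right-hand sides over $j=1,\dots,k$ is at most $h(\cic{x})\leq\log|N|$. Adding the $k$ inequalities \eqref{e3} we obtain $k\,h(G)\leq(kg+n)\log|N|$.
\end{proof}

For non-abelian chief factors we need the following result.

\begin{theo}[\cite{LM97}, \cite{DL13}]\label{monolithic}
Let $L$ be a finite group with a unique minimal normal subgroup $N$, and suppose that $N$ is non-abelian. Let $e\geq2$ and let $l_1,\dots,l_e$ generate $L$ modulo $N$. Then at least half of the tuples in $l_1N\times\dots\times l_eN$ generate $L$.
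\end{theo}

More precisely, $d(L)\leq e$ by \cite{LM97}, the proportion of generating tuples does not depend on $l_1,\dots,l_e$ by \cite{Gas55}, and it is at least $1/2$ by \cite{DL13}.

\begin{reptheorem}{roots}
Let $G$ be a group, $x_1,\dots,x_n\in G$ and $g\geq 1$. Let $m_1,\dots,m_k$ be pairwise coprime positive integers. If $G$ has an $(m_j,g)$-root series for $x_1,\dots,x_n$ for every $j$, then $d(\widehat G)\leq g+\lceil n/k\rceil+1$.
\end{reptheorem}

\begin{proof}
Put $e=g+\lceil n/k\rceil+1\geq2$. Suppose that $G$ has a finite quotient $Q$ with $d(Q)>e$, and take one of least order. Let $N$ be a minimal normal subgroup of $Q$ and let $q_1,\dots,q_e$ generate $Q$ modulo $N$. Each of the $|N|^e$ tuples in $q_1N\times\dots\times q_eN$ generates a proper subgroup $S$ with $SN=Q$. If $S\cap N$ is normal in $Q$, then it is trivial and $S$ is a complement of $N$.

A complement of $N$ contains exactly one of the tuples, and it is the image of a lift of the epimorphism $G\to Q/N$. By Proposition \ref{lifts}, at most $|N|^{e-1}$ tuples generate a complement.

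If $N$ is abelian, then $S\cap N$ is always normal in $SN=Q$. So all $|N|^e$ tuples generate complements, which is impossible.

If $N$ is non-abelian, put $C=C_Q(N)$. The group $Q/C$ has the unique minimal normal subgroup $NC/C\cong N$. By Theorem \ref{monolithic} at least $|N|^e/2$ tuples satisfy $SC=Q$. For these tuples $S\cap N$ is normalized by $S$ and by $C$, so $S$ is a complement. Thus $|N|\leq2$, which is again impossible.
\end{proof}

\section{Saturated subgroups of cusped $3$-manifold groups}\label{sec4}

A proper subgroup of finite index in $P\in\calP$ may have the same image in $\Gamma_t$ as $P$. So the geometry of $\rho_t(H)$ need not resemble that of $H$. In this section we single out subgroups for which it does, and we show that there are enough of them.

\begin{df}
A subgroup $H\leq\Pi$ is \emph{saturated} if, for every $P\in\calP$, the intersection $H\cap P$ is either cyclic or equal to $P$.
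\end{df}

\subsection{Reduction to the saturated case}

The next two proofs adapt the arguments of Scott's coherence theorem \cite{Sco73}.

\begin{lemma}\label{indecomposable}
Let $\Lambda\leq\Pi$ be saturated and let $J\leq\Lambda$ be finitely generated, freely indecomposable and non-cyclic. Then $J$ lies in a finitely generated, freely indecomposable, saturated subgroup of $\Lambda$.
\end{lemma}

\begin{proof}
Put $V=\HH^3/\Lambda$. As $J$ is finitely presented, the inclusion $J\to\Lambda$ is induced by a map from a finite $2$-complex to $V$. Hence it factors, up to conjugation, through $\pi_1(W)\to\Lambda$ for some compact $3$-dimensional submanifold $W\subset V$. Choose such a $W$ for which the sum of the squares of the genera of the components of $\partial W$ is minimal.

Suppose that some component of $\partial W$ is not $\pi_1$-injective in $V$. By the loop theorem $\partial W$ has a compressing disc whose interior misses $\partial W$. If the disc lies outside $W$, add a neighbourhood of it to $W$. If it lies inside $W$, cut $W$ along it. In that case $\pi_1(W)$ is the free product of the groups of the pieces and possibly $\Z$. By the Kurosh subgroup theorem the copy of $J$ in $\pi_1(W)$ is conjugate into the group of one piece, and we keep that piece. In both cases the sum decreases, contrary to the choice of $W$.

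Therefore $\Lambda$ acts without inversions on the tree dual to $\partial W$, and the edge stabilizers are fundamental groups of closed orientable surfaces. Moreover $J\leq\Lambda_v\cong\pi_1(W)$ for some vertex $v$.

We show that $\Lambda_v$ is saturated. Suppose that $\Lambda_v\cap P$ has finite index in $P\in\calP$. Then $P\leq\Lambda$, and $P$ has a finite orbit on the tree, so it fixes a vertex $v'$. If $v'\neq v$, then $\Lambda_v\cap P$ fixes the first edge of $[v,v']$. The corresponding surface is then a torus, and the stabilizer $P_0$ of this edge is a subgroup of finite index in $P$. The torus lifts to an embedded torus in $\HH^3/P\cong T^2\times\R$ which represents $[P:P_0]$ times a generator of $H_2$. A closed connected surface in $T^2\times\R$ separates, so its intersection number with a vertical line is $0$ or $\pm1$. Hence $P=P_0\leq\Lambda_v$.

Finally, $J$ lies in a freely indecomposable free factor of $\Lambda_v$. This factor is saturated, because a free factor contains the centralizer of each of its non-trivial elements.
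\end{proof}

\begin{prop}\label{saturation}
Every finitely generated subgroup $H\leq\Pi$ lies in a finitely generated saturated subgroup $H^*$ with $\beta(H^*)=\beta(H)$.
\end{prop}

\begin{proof}
Let $\Lambda\leq\Pi$ be the preimage of the span of $H$ in $H_1(X;\Q)$. It is closed under taking roots, so it is saturated. Among the finitely generated subgroups of $\Lambda$ containing $H$, choose one of least complexity, say $J_1*\cdots*J_a*F$. Enlarge each $J_i$ to a subgroup $J_i^*\leq\Lambda$ by Lemma \ref{indecomposable}, and put $H^*=\cic{J_1^*,\dots,J_a^*,F}$. Then $H\leq H^*\leq\Lambda$, so $\beta(H^*)=\beta(H)$.

By minimality and Theorem \ref{scott} (ii), the natural epimorphism $J_1^**\cdots*J_a^**F\to H^*$ is an isomorphism. If $H^*\cap P\cong\Z^2$, then this intersection is conjugate in $H^*$ into some $J_i^*$. As $J_i^*$ is saturated, $P\leq H^*$.
\end{proof}

\subsection{Saturated subgroups under generic filling}

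The results of this subsection are versions for $\HH^3$ of the theorems of Groves and Manning on quasiconvexity under wide fillings \cite{GM21}. We give direct proofs.

Let $H\leq\Pi$ be a geometrically finite saturated subgroup containing a member of $\calP$, and keep the notation of Subsection \ref{subsGF}. Put $o_0=o$ and $C_0=1$. For $1\leq i\leq u$ choose a point $o_i\in\calC$ in the interior of $B(P_i)$. Let $A$ be the finite set of $a\in H$ with $\dist(o,ao)\leq2R+1$.

\begin{df}
The graph $\Theta_t$ has vertices $(\gamma,i)$, where $\gamma\in\rho_t(H)$ and $0\leq i\leq u$. Distinct vertices are joined as follows:
\begin{itemize}
\item \emph{short edges} join $(\gamma,0)$ to $(\gamma\rho_t(a),0)$ for $a\in A$, and to $(\gamma,i)$ for $i\geq1$;
\item \emph{tube edges} join $(\gamma,i)$ to $(\gamma\rho_t(c),i)$ for $c\in C_i$.
\end{itemize}
We map $\Theta_t$ to $\HH^3$ by sending $(\gamma,i)$ to $\gamma o_i$ and edges to geodesic segments. Each edge has the length of its image. The graph $\Theta$ is defined in the same way, with the identity of $H$ in place of $\rho_t$.
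\end{df}

Short edges have bounded length. For large $t$ the tube edges at $(\gamma,i)$ are mapped into the convex set $\gamma B_t(P_i)$. By Theorem \ref{thurston} (i) and (ii) all edge lengths are bounded away from $0$. Since $H$ is saturated, Lemma \ref{wide} applies to each $C_i$, and we obtain the following.
\begin{itemize}
\item[$(*)$] A sequence of edge paths in $\Theta_t$ of bounded length starting at $(1,i)$ consists, along a subsequence, of the images under $\rho_t$ of one edge path in $\Theta$.
\end{itemize}

\begin{lemma}\label{quasigeodesic}
The graphs $\Theta_t$ are connected. For large $t$, their shortest edge paths are mapped to quasigeodesics of $\HH^3$ with constants independent of $t$.
\end{lemma}

\begin{proof}
We first consider $\Theta$. For $h,h'\in H$, cut $[ho,h'o]\subset\calC$ into its intersections with the horoballs $h''B(P_i)$, $h''\in H$, and segments of length at most $1$ in $\calC^0$. The horoballs are at distance at least $1$ from each other, so the number of pieces can be taken to be at most linear in $\dist(ho,h'o)$. Move each cut point by at most $R$ into $Ho$, choosing a point of $h''C_io$ if it lies on $h''\partial B(P_i)$. Each piece is then replaced by an edge path of $\Theta$ which is longer by at most a constant. So $\Theta$, and hence $\Theta_t$, is connected. Moreover, there is $\kappa\geq1$ such that vertices of $\Theta$ whose images are at distance $l$ are joined by an edge path of length at most $\kappa(l+1)$.

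Put $R_1=R+\max_i\dist(o,o_i)$ and fix $L>0$. We claim that the following holds for large $t$. Let $\sigma_t$ be a subpath, of length at most $L$, of a shortest edge path in $\Theta_t$. Assume that each end of $\sigma_t$ is a vertex or lies on a tube edge, and let $y_t,y_t'\in\HH^3$ be the images of the ends. Then
\begin{equation}\label{local}
\operatorname{length}(\sigma_t)\leq\kappa\bigl(\dist(y_t,y_t')+4R_1+2\bigr).
\end{equation}
The constants here do not depend on $L$, and short edges have bounded length. So the claim implies the lemma, by the local-to-global principle for quasigeodesics (see \cite[Lemma 3.7]{KW04}).

Suppose that \eqref{local} fails for infinitely many $t$. Then $\sigma_t$ contains a vertex, and after a translation its first vertex is $(1,i)$. By $(*)$ we may assume that $i$ is fixed and that the last vertex of $\sigma_t$ is $(\rho_t(h),i')$ for fixed $h\in H$ and $i'$. Completing the end edges of $\sigma_t$ gives a shortest edge path $\sigma_t^+$ from a vertex $(\rho_t(c_t),i)$ to a vertex $(\rho_t(hc_t'),i')$, where $c_t\in C_i$ and $c_t'\in C_{i'}$. If $i=i'$ and $h\in C_i$, then these two vertices are equal or adjacent. In that case $\sigma_t^+$ is mapped to a geodesic and \eqref{local} holds. So $B(P_i)\neq hB(P_{i'})$ when $i,i'\geq1$.

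We may also assume that $y_t\to y$ and $y_t'\to y'$. If $i=0$, then $y=o$. If $i\geq1$, then $y_t$ lies on the segment $[o_i,\rho_t(c_t)o_i]\subset B_t(P_i)$. By Lemma \ref{wide}, a subsequence of these segments converges either to a segment with ends in $C_io_i$ or to a ray in $B(P_i)$. Such a ray ends at the fixed point of $P_i$, which is a limit point of $H$. In both cases $y\in\calC\cap B(P_i)$. Likewise $y'=ho$ if $i'=0$, and $y'\in\calC\cap hB(P_{i'})$ otherwise.

Let $z$ be the point where $[y,y']$ leaves $B(P_i)$, with $z=y$ if $i=0$. Let $z'$ be the point where it enters $hB(P_{i'})$, with $z'=y'$ if $i'=0$. The points $y,z,z',y'$ occur in this order on a segment of $\calC$. Choose $c\in C_i$ and $c'\in C_{i'}$ such that $co_i$ and $hc'o_{i'}$ are within $R_1$ of $z$ and $z'$ respectively. Join $(c,i)$ to $(hc',i')$ by an edge path $\tau$ in $\Theta$ of length at most $\kappa(\dist(z,z')+2R_1+1)$.

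Adding at most one tube edge at each end of $\rho_t(\tau)$ gives an edge path with the same ends as $\sigma_t^+$. Since $\sigma_t^+$ is shortest, the triangle inequality gives
$$\operatorname{length}(\sigma_t)\leq\dist(y_t,\rho_t(c)o_i)+\operatorname{length}(\rho_t(\tau))+\dist(\rho_t(hc')o_{i'},y_t').$$
The right-hand side tends to a limit which is at most $\kappa(\dist(y,y')+4R_1+1)$. So \eqref{local} holds for large $t$ in our subsequence, a contradiction.
\end{proof}

\begin{prop}\label{hull}
Let $H\leq\Pi$ be a geometrically finite saturated subgroup containing a member of $\calP$.
\begin{enumerate}[(i)]
\item For large $t$ the set $\Hull(\rho_t(H))$ lies in a bounded neighbourhood of $\Sigma_t=\bigcup_{i=1}^u\rho_t(H)B_t(P_i)$.
\item If $\rho_t(H)=\Gamma_t$ for infinitely many $t$, then $H=\Pi$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) As $u\geq1$, the image of $\Theta_t$ lies in a bounded neighbourhood of $\Sigma_t$. Each tube of $\Sigma_t$ is convex and contains the image of a vertex. By Lemma \ref{quasigeodesic} and the stability of quasigeodesics, $\Sigma_t$ is quasiconvex with a bounded constant. Hence its closed convex hull $\Sigma_t'$ lies in a bounded neighbourhood of $\Sigma_t$. Being $\rho_t(H)$-invariant, $\Sigma_t'$ accumulates on the whole limit set of $\rho_t(H)$ and contains the axes of its non-trivial elements. Neighbourhoods of convex sets are convex, so it suffices to show that $E(\rho_t(H))$ lies in a bounded neighbourhood of $\Sigma_t'$.

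Let $1\neq\gamma\in\rho_t(H)$ move $y$ at most $100\delta$. Moving $y$ a distance $s$ towards the axis of $\gamma$ multiplies $\sinh(\dist(y,\gamma y)/2)$ by at most $2e^{-s}$. So after a bounded distance we reach either the axis, which lies in $\Sigma_t'$, or a point that $\gamma$ moves at most $\varepsilon$. Such a point lies in a tube $B$ around the axis of $\gamma$. This axis is at bounded distance from $\Sigma_t$, and the radius of $B$ tends to infinity. So for large $t$ the tube $B$ meets $\Sigma_t$, and therefore $B\subseteq\Sigma_t$.

(ii) Let $g\in\Pi$. By Lemma \ref{quasigeodesic}, for infinitely many $t$ the vertices $(1,0)$ and $(\rho_t(g),0)$ are joined by an edge path of bounded length. By $(*)$ there is $h\in H$ with $\rho_t(g)=\rho_t(h)$ for infinitely many $t$. In the limit $g=h$.
\end{proof}

\section{The rank of generic Dehn fillings}\label{sec5}

We now show that a generating set of $\Gamma_t$ can be gathered, step by step, into the image of a single subgroup of $\Pi$. Each step costs only a few dimensions of $H_1(X;\Q)$.

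\begin{reptheorem}{fillings}
Let $X$ be a compact orientable $3$-manifold with non-empty boundary whose interior is hyperbolic of finite volume, and let $(M_t)$ be a generic sequence of closed Dehn fillings of $X$. Then $d(\pi_1(M_t))>b_1(X)/5$ for all large $t$.
\end{reptheorem}

\begin{proof}
Let $a,e\geq0$ and let $H_1,\dots,H_a$ be finitely generated subgroups of $\Pi$, each containing a member of $\calP$. Call $(H_1,\dots,H_a;e)$ a \emph{system} if
\begin{enumerate}[(a)]
\item for infinitely many $t$, the group $\Gamma_t$ is generated by $e$ elements together with one conjugate of each $\rho_t(H_i)$;
\item $\beta(H_1)+\dots+\beta(H_a)+2a+5e\leq b_1(X)$.
\end{enumerate}
If the theorem fails, there is a system with $a=0$. Choose a system with $a+2e$ minimal, and pass to the subsequence given by (a). By Proposition \ref{saturation} we may assume that every $H_i$ is saturated. By (b) we have $\beta(H_i)\leq b_1(X)-2$. So $H_i\neq\Pi$, and $H_i$ is geometrically finite by Lemma \ref{tame}.

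Apply Theorem \ref{nielsen}. The group $\Gamma_t$ is freely indecomposable and non-cyclic, so the first alternative forces $a=1$, $e=0$ and $\rho_t(H_1)=\Gamma_t$. By Proposition \ref{hull} (ii) this happens for only finitely many $t$. Thus, along a subsequence, $\Gamma_t$ is generated by subgroups $U_i=\alpha_i\rho_t(H_i)\alpha_i^{-1}$ and elements $\gamma_1,\dots,\gamma_e$ for which one of the three cases of Theorem \ref{nielsen} holds with fixed indices. Here $\alpha_i,\gamma_j\in\Gamma_t$ depend on $t$. In each case we pass to a further subsequence and find a system with smaller $a+2e$.

\medskip
Case 1. $\Hull(U_i)$ and $\Hull(U_j)$ are at bounded distance, where $i\neq j$. By Proposition \ref{hull} (i) and Lemma \ref{two tubes} there are fixed $g\in\Pi$ and $P,P'\in\calP$ with
$$H_i\cap P\neq1,\qquad H_j\cap P'\neq1,\qquad\alpha_i^{-1}\alpha_j\in\rho_t(H_iPgP'H_j).$$
Put $H=\cic{H_i,P,gP'g^{-1},gH_jg^{-1}}$. Then $\alpha_i\rho_t(H)\alpha_i^{-1}$ contains $U_i$ and $U_j$. Since $P$ and $P'$ have rank $2$ and meet $H_i$ and $H_j$ non-trivially, $\beta(H)\leq\beta(H_i)+\beta(H_j)+2$. Replace $H_i$ and $H_j$ by $H$.

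\medskip
Case 2. $\Hull(U_i)$ and $\gamma_j\Hull(U_i)$ are at bounded distance. In the same way $\alpha_i^{-1}\gamma_j\alpha_i\in\rho_t(H_iPgP'H_i)$ for fixed $g$, $P$ and $P'$, where $P$ and $P'$ both meet $H_i$ non-trivially. Replace $H_i$ by $\cic{H_i,P,P',g}$ and $e$ by $e-1$. This raises $\beta(H_i)$ by at most $3$.

\medskip
Case 3. $\gamma_j$ moves a point a bounded distance. By Theorem \ref{thurston} (iv) this point is at bounded distance from a tube $\alpha B_t(P)$, where $\alpha\in\Gamma_t$ and we may assume that $P$ is fixed. By Lemma \ref{two tubes}, $\alpha^{-1}\gamma_j\alpha\in\rho_t(PgP)$ for a fixed $g$. Add the subgroup $H_{a+1}=\cic{P,g}$, for which $\beta(H_{a+1})\leq3$, and replace $e$ by $e-1$.

\medskip
In all cases (a) and (b) are preserved and $a+2e$ decreases. This contradiction proves the theorem.
\end{proof}

\section{Fillings of covers of the Borromean rings complement}\label{sec6}

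To apply Theorem \ref{roots} we need many root series for the same elements. We obtain them from a link that lies in the fibres of $k$ different fibrations, with $k$ different framings.

\subsection{Surgery along curves in fibres}

A simple closed curve in a fibre of a fibred $3$-manifold has a preferred longitude, obtained by pushing it off the fibre. We call it the \emph{fibre slope}.

\begin{lemma}\label{surgery}
Let $Y$ be a compact $3$-manifold that fibres over the circle with connected fibre $F$. Let $K_1,\dots,K_n$ be disjoint simple closed curves in the interior of $Y$, each lying in a fibre. Let $Z$ be obtained by surgery on each $K_i$ along a slope having intersection number $m\geq1$ with the fibre slope. Then $\pi_1(Z)$ has an $(m,d(\pi_1(F))+1)$-root series for the elements $x_1,\dots,x_n$ represented by the cores of the surgery solid tori.
\end{lemma}

\begin{proof}
Push the curves slightly so that they lie in distinct fibres, and cut $Y$ along a fibre that misses them. After renumbering we get $F\times[0,n]$ with $K_i\subset F\times\{i-\frac12\}$. Let $A_i\subset F$ be an annular neighbourhood of the projection of $K_i$. Let $Z_i$ and $V_i$ be the results of the surgery on $F\times[0,i]$ and on $A_i\times[i-1,i]$ respectively.

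Then $V_i$ is a solid torus whose core is freely homotopic to $x_i$, and $Z_i$ deformation retracts onto $Z_{i-1}\cup V_i$. The annulus $Z_{i-1}\cap V_i=A_i\times\{i-1\}$ has the fibre slope, so it winds $m$ times around $V_i$. By van Kampen's theorem, $\pi_1(Z_i)$ is generated by the image of $\pi_1(Z_{i-1})$ and the core $y_i$ of $V_i$, and $y_i^m$ lies in that image. Finally, $\pi_1(Z)$ is generated by the image of $\pi_1(Z_n)$ and one more element $w$. Let $G_i$ be generated by $w$ and the image of $\pi_1(Z_i)$.
\end{proof}

\subsection{A knot with many fibre slopes}

Fix $k\geq3$. In the torus $\R^3/(\Z\times\Z\times4k\Z)$, with coordinates $x,y,z$, consider the circle $K=\{x=y=0\}$ and, for $v\in\Z/4k\Z$, the circles
$$L_v=\{y=\tfrac12,\ z=v\}\ \text{ for even } v,\qquad L_v=\{x=\tfrac12,\ z=v\}\ \text{ for odd } v.$$
Let $Y$ be the complement of the open $\frac14$-neighbourhoods of the $L_v$. The quotient of the interior of $Y\setminus K$ by $z\mapsto z+2$ is homeomorphic to the complement of the three standard disjoint coordinate circles in a $3$-torus. It is well known that this is the complement of the Borromean rings (see \cite[Section 2]{HP22} for a proof). So the interior of $Y\setminus K$ is hyperbolic of finite volume.

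Let $\lambda$ be the longitude of $K$ parallel to the $z$-axis, and let $\mu$ be the meridian, oriented anticlockwise in the $(x,y)$-plane.

\begin{df}
A pair $(\xi,\eta)$ of smooth real functions on $\R/4k\Z$ is \emph{admissible} if there are integers $c_v$ such that, on $[v-\frac78,v+\frac78]$, we have $\xi=c_v$ for even $v$ and $\eta=c_v$ for odd $v$. For such a pair define $f_{\xi,\eta}:Y\to\R/\Z$ by
$$f_{\xi,\eta}(x,y,z)=\xi(z)x+\eta(z)y,\qquad x,y\in[-\tfrac12,\tfrac12].$$
\end{df}

Near a point of $Y$ with $x=\pm\frac12$ the function $\xi$ is a constant integer. The same holds for $\eta$ near a point with $y=\pm\frac12$. So $f_{\xi,\eta}$ is well defined and smooth.

\begin{lemma}\label{fibration}
Let $(\xi,\eta)$ be admissible, with $c_0=1$ and all $c_v\neq0$. Then $f=f_{\xi,\eta}$ is a fibration with connected fibre $F$, and $-\chi(F)=\sum_v|c_v|$. The knot $K$ lies in a fibre. Its fibre slope is $\lambda+w\mu$, where $w$ is the winding number of the loop $z\mapsto(\xi(z),\eta(z))$ around the origin.
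\end{lemma}

\begin{proof}
The piece $Y_v=Y\cap\{|z-v|\leq\frac12\}$ is the product of a pair of pants and a circle parallel to $L_v$. Along these circles $f$ has derivative $c_v\neq0$. So $f$ and $f|_{\partial Y}$ are submersions, and $f$ is a fibration. The fibre is connected because $c_0=1$ makes $f$ surjective on fundamental groups. The surface $F\cap Y_v$ covers the pair of pants with degree $|c_v|$, and these surfaces are glued along circles. This gives $\chi(F)$. Finally, $f$ vanishes on $K$ and its gradient along $K$ is $(\xi(z),\eta(z),0)$.
\end{proof}

\begin{prop}\label{link}
There are a compact $3$-manifold $\widetilde Y$ with non-empty boundary and a link $K_1\cup\dots\cup K_n\subset\widetilde Y$ with $n=k^6$ components, with meridians $\mu_i$ and longitudes $\lambda_i$, such that:
\begin{enumerate}[(i)]
\item the interior of the link exterior is hyperbolic of finite volume;
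\item for $j=1,\dots,k$, the manifold $\widetilde Y$ fibres over the circle with connected fibre $\widetilde F_j$, where $d(\pi_1(\widetilde F_j))\leq2k^5+2k^4+1$, and every $K_i$ lies in a fibre with fibre slope $\lambda_i+j\mu_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose admissible pairs $(\xi,\eta)$ and $(\zeta,0)$ whose values $(c_{4l-4},c_{4l-3},c_{4l-2},c_{4l-1})$, for $l=1,\dots,k$, are $(1,1,2l-1,-1)$ and $(0,0,1,0)$ respectively. For $j=1,\dots,k$ put $f_j=f_{\xi-2j\zeta,\eta}$. The values of this pair are $(1,1,c,-1)$, where $c=2(l-j)-1$ is odd and $|c|\leq2k-1$. As $z$ runs from $4l-\frac72$ to $4l+\frac12$, the corresponding loop follows, up to homotopy in $\R^2\setminus\{0\}$, the rectangle
$$(1,1)\to(c,1)\to(c,-1)\to(1,-1)\to(1,1).$$
It winds once around the origin if $c<0$, that is, if $l\leq j$, and not at all otherwise. By Lemma \ref{fibration}, $f_j$ is a fibration whose fibre $F_j$ has $-\chi(F_j)\leq2k(k+1)$, and the fibre slope of $K$ is $\lambda+j\mu$.

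Let $\varphi,\psi:\pi_1(Y)\to\Z$ be induced by $f_{\xi,\eta}$ and $f_{\zeta,0}$, so that $f_j$ induces $\varphi-2j\psi$. The homomorphism $(\varphi,\psi)$ maps onto $\Z^2$, since it sends the circles $\{y=0,z=0\}$ and $\{y=0,z=2\}$ to $(1,0)$ and $(1,1)$. Put $q=k^3$ and let $\widetilde Y\to Y$ be the regular cover of degree $n=q^2$ defined by $(\varphi,\psi)$ modulo $q$. Both $\varphi$ and $\psi$ vanish on $K$. So the preimage of $K$ has $n$ components $K_i$, each mapped homeomorphically onto $K$, and $\mu,\lambda$ lift to $\mu_i,\lambda_i$. Statement (i) follows from the hyperbolicity of $Y\setminus K$.

The image of $\pi_1(\widetilde Y)$ under $\varphi-2j\psi$ is $q\Z$. Hence $f_j$ lifts to a fibration $\widetilde Y\to\R/q\Z$ with connected fibre $\widetilde F_j$, which covers $F_j$ with degree $n/q=q$. Each $K_i$ lies in a fibre, with fibre slope $\lambda_i+j\mu_i$. As $\widetilde F_j$ has boundary, $d(\pi_1(\widetilde F_j))=1-q\chi(F_j)\leq1+2k^4(k+1)$.
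\end{proof}

\subsection{The closed and the cusped case}

\begin{reptheorem}{closed}
For every integer $k\geq 3$ there are infinitely many closed orientable hyperbolic $3$-manifolds $M$ such that
$$d(\widehat{\pi_1(M)})\leq 4k^5\qquad\text{and}\qquad d(\pi_1(M))>k^6/5.$$
\end{reptheorem}

\begin{proof}
Let $X$ be the exterior of the link of Proposition \ref{link}. On the torus around $K_i$ use the basis $(\mu_i,\lambda_i)$, and on each component of $\partial\widetilde Y$ choose any basis. For $t\geq1$ put $b=t\cdot k!$, and let $M_t$ be the filling of $X$ along the slope with coordinates $(b^2+1,b)$ on every boundary torus.

For integers $(s_1,s_2)\neq(0,0)$ we have $|(b^2+1)s_2-bs_1|\to\infty$, so $(M_t)$ is generic. For large $t$ the manifolds $M_t$ are hyperbolic. Their systoles tend to $0$, so by Mostow rigidity infinitely many of them are distinct. By Poincar\'e--Lefschetz duality $b_1(X)$ is at least the number of boundary tori, so $b_1(X)\geq k^6$. Theorem \ref{fillings} gives $d(\pi_1(M_t))>k^6/5$ for large $t$.

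Let $Z_t\subset M_t$ be obtained by filling only the tori around $K_1,\dots,K_n$. The intersection number of the filling slope with $\lambda_i+j\mu_i$ is
$$m_j=b^2+1-jb,\qquad j=1,\dots,k.$$
These positive integers are pairwise coprime. Indeed, a prime dividing $m_j$ and $m_{j'}$, where $j\neq j'$, divides $(j-j')b$. It then divides $b$, because $k!$ divides $b$, whereas $m_j\equiv1\pmod b$.

By Proposition \ref{link} and Lemma \ref{surgery}, for every $j$ the group $\pi_1(Z_t)$ has an $(m_j,2k^5+2k^4+2)$-root series for the $n=k^6$ cores. Theorem \ref{roots} gives
$$d(\widehat{\pi_1(Z_t)})\leq(2k^5+2k^4+2)+k^5+1\leq4k^5,$$
as $k\geq3$. Since $\pi_1(M_t)$ is a quotient of $\pi_1(Z_t)$, the same bound holds for $M_t$.
\end{proof}

\begin{reptheorem}{cusped}
For every integer $k\geq 3$ there are infinitely many orientable hyperbolic $3$-manifolds $M$ of finite volume with one cusp such that $d(\widehat{\pi_1(M)})\leq 4k^5$ and $d(\pi_1(M))>k^6/5$.
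\end{reptheorem}

\begin{proof}
In the previous proof leave one component of $\partial\widetilde Y$ unfilled, and let $M_t'$ be the interior of the result. By the Dehn surgery theorem, for large $t$ these manifolds are hyperbolic of finite volume with one cusp, and their systoles tend to $0$. The epimorphisms $\pi_1(Z_t)\to\pi_1(M_t')\to\pi_1(M_t)$ give both inequalities.
\end{proof}

\end{document}
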